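# Eigenfunctions at the critical exponent: a criterion, the geometric obstruction, and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M,g)$ be a closed manifold of dimension $n\ge2$ and let $p=2(n+1)/(n-1)$. Sogge asked for a necessary and sufficient condition for $\|e_\lambda\|_p=o(\lambda^{1/p})$. He also asked whether non-concentration on $\lambda^{-1}$-balls and on $\lambda^{-1/2}$-tubes suffices, and proved that it does when there are no conjugate points. We give a necessary and sufficient condition on every manifold. We then find the hypothesis that replaces "no conjugate points" and is optimal for shrinking spectral windows. Finally, we answer the second question negatively for exact eigenfunctions in every dimension.

## 1. Introduction

Let $(M,g)$ be smooth, closed and connected. Put $d=n-1$, $p=2+4/d$ and $P=\sqrt{-\Delta_g}$, and write $\|\cdot\|$ for the $L^2$ norm.

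A *cluster* at frequency $\lambda\ge2$ is a function $u$ with $\|u\|=1$ and $P$-spectrum in $[\lambda-1,\lambda+1]$. A *narrow sequence* is a sequence of clusters $u_j$ with spectrum in $[\lambda_j-\delta_j,\lambda_j+\delta_j]$, where $\lambda_j\to\infty$ and $\delta_j\to0$. Normalized eigenfunctions with $\lambda_j\to\infty$ form narrow sequences. Sogge [S1] proved that clusters satisfy
$$\|u\|_q\lesssim\lambda^{\mu(q)},\qquad \mu(q)=\max\Big\{\frac d2\Big(\frac12-\frac1q\Big),\ \frac d2-\frac nq\Big\},\qquad \mu(p)=\frac1p. \tag{1.1}$$

For a geodesic segment $\gamma$ of length $r\in[\lambda^{-1},1]$, let $T_\lambda(\gamma)$ be its $(r/\lambda)^{1/2}$-neighbourhood. Define
$$K_r(u)=r^{-1/2}\sup_{|\gamma|=r}\|u\|_{L^2(T_\lambda(\gamma))},\qquad K(u)=\sup_{\lambda^{-1}\le r\le1}K_r(u).$$
Conditions (1.6) and (1.9) of [S4] are the two endpoint conditions
$$K_{1/\lambda_j}(u_j)\to0\qquad\text{and}\qquad K_1(u_j)\to0. \tag{S}$$

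### Previous results

The first condition in (S) is equivalent to an $o(1)$ improvement of (1.1) for $q>p$. The second is equivalent to such an improvement for $2<q<p$ [S2, BS1, S4]. Theorem 2.1 of [S4] states that, for eigenfunctions on manifolds without conjugate points, (S) implies an improvement at $q=p$. That paper leaves two questions open.

1. What is a necessary and sufficient condition for improvement at $q=p$?
2. Is (S) sufficient on every manifold?

Later work at the critical exponent gives rates under global geometric hypotheses. For nonpositive curvature, logarithmic gains are due to Blair–Sogge [BS3], Blair–Huang–Sogge [BHS] and, in sharp form, Huang–Sogge [HS]. Zhang [Zh] recently proved sharp logarithmic gains on products and on all manifolds without conjugate points. This subsumes [S4, Theorem 2.1], but does not address the two questions.

For $q>p$, more general dynamical conditions appear in [STZ, SZ, CG]. For $q<p$, Blair [Bl] obtains gains when the linearized geodesic flow expands uniformly, and notes that a corresponding critical result is missing.

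### New results

The first theorem answers Question 1.

**Theorem 1.** There is $\kappa=\kappa(n)>0$ such that, on every $(M,g)$, all clusters satisfy
$$C^{-1}K(u)\le\lambda^{-1/p}\|u\|_p\le C\,K(u)^\kappa,\qquad C=C(M,g).$$
In particular, $\|u_j\|_p=o(\lambda_j^{1/p})$ if and only if $K(u_j)\to0$.

Call a closed geodesic $\gamma:\mathbb R\to M$

- *stable* if all its normal Jacobi fields are bounded on $\mathbb R$;
- *focusing* if, for some choice of origin and some period $L>0$ (not necessarily the least), every normal Jacobi field with $J(0)=0$ satisfies $J(L)=0$ and is bounded on $\mathbb R$.

**Theorem 2.**

(a) Condition (S) implies $\|u_j\|_p=o(\lambda_j^{1/p})$ for all narrow sequences if and only if $M$ has no focusing closed geodesic.

(b) All narrow sequences satisfy $K_1(u_j)\to0$ if and only if $M$ has no stable closed geodesic.

(c) All narrow sequences satisfy $\|u_j\|_p=o(\lambda_j^{1/p})$ if and only if they all satisfy $\|u_j\|_\infty=o(\lambda_j^{d/2})$ and $M$ has no stable or focusing closed geodesic.

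Part (a) contains [S4, Theorem 2.1] and is its optimal form for shrinking windows. The linear Poincaré map of a focusing geodesic, over the period $L$, has repeated eigenvalues; see (5.1). This does not occur for generic metrics [KT, A]. So the answer to Question 2 is yes for generic metrics on any $M$. In general it is no, even when (S) holds for all eigenfunctions.

**Theorem 3.** For every $n\ge2$ there is a smooth metric on $S^1\times S^{n-1}$ whose eigenspace projections $E_\lambda$ satisfy
$$\|E_\lambda\|_{2\to q}=o(\lambda^{\mu(q)})\ \text{ for all }q\in(2,\infty]\setminus\{p\},\qquad \limsup_{\lambda\to\infty}\lambda^{-1/p}\|E_\lambda\|_{2\to p}>0 .$$

To my knowledge these theorems are new, except for the classical fact that stable geodesics carry Gaussian beams [R]. Unlike [HS, Zh, Bl], they give no rate of decay in $\lambda$. Theorem 1 is a manifold analogue of the refined Stein–Tomas inequalities (see [FLS]). The relevance of intermediate scales was pointed out in [BS3].

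## 2. Quoted estimates

**Lorentz bound** [BaS]. Clusters satisfy $\|u\|_{L^{p,2}}\lesssim\lambda^{1/p}$.

**Ball bound.** If $v$ has spectrum in a unit interval, then $\|v\|_{L^2(B(x,r))}\lesssim r^{1/2}\|v\|$ for all $r>0$. Above the wavelength this is [S4, (2.24)], and below it follows from (1.1) with $q=\infty$. Summing over unit intervals gives, for all $v$ and $\lambda$,
$$\|v\|_{L^2(B(x,r))}\lesssim r^{1/2}\big(\|v\|+\|(P-\lambda)v\|\big). \tag{2.1}$$
In particular $K(u)\lesssim1$ for clusters.

**Subcritical bound** [BS2, Theorem 1.1]. Fix $q_0\in(2(n+2)/n,\,p)$ and put $\beta=p/q_0-1$. On a fixed closed manifold, suppose that $\Lambda_j\to\infty$, $\|\psi_j\|=1$, and $\|(\Delta+\Lambda_j^2)^l\psi_j\|=O(\Lambda_j^l)$ for $1\le l\le n$. Then
$$\|\psi_j\|_{q_0}=O\big(\Lambda_j^{\mu(q_0)}K_1(\psi_j)^\beta\big), \tag{2.2}$$
where $K_1$ is taken at frequency $\Lambda_j$.

**Local kernel.** Fix a small $\varepsilon=\varepsilon(M,g)>0$. Choose a real $\chi$ with $\hat\chi\in C_c^\infty(-\varepsilon,\varepsilon)$, $\chi(0)=1$ and $\chi\ge\frac12$ on $[-1,1]$. Put $X=\chi(\lambda-P)$. For $\varrho=\operatorname{dist}(z,z')\ge\lambda^{-1}$, the Hadamard parametrix [S3] gives
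$$X^2(z,z')=(\lambda/\varrho)^{d/2}\Big(\sum_\pm e^{\pm i\lambda\varrho}a_\pm(z,z')+O\big((\lambda\varrho)^{-1}\big)\Big), \tag{2.3}$$
with $a_\pm$ Lipschitz and independent of $\lambda$.

We also use two elementary facts. First, a tube enlarged by a bounded factor is covered by boundedly many tubes of the original size, because geodesics depend in a Lipschitz way on their initial data. Hence $K_r\asymp K_{r'}$ when $r\asymp r'$. Second, clusters are reproduced by a smooth function of $P/\lambda$, whose kernel is $O(\lambda^n(1+\lambda\varrho)^{-N})$. Hence
$$\|u\|_\infty\asymp\lambda^{d/2}K_{1/\lambda}(u). \tag{2.4}$$

## 3. Proof of Theorem 1

The lower bound is Hölder's inequality, since $|T_\lambda(\gamma)|^{1/2-1/p}\lesssim r^{1/2}\lambda^{-1/p}$. For the upper bound we apply (2.2) at every scale.

**Lemma 3.1.** Let $u$ be a cluster, $x\in M$, $\lambda^{-1}\le r\le1$ and $\Lambda=\lambda r$. Then
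$$r^{d/2-n/q_0}\|u\|_{L^{q_0}(B(x,r))}\lesssim\Lambda^{\mu(q_0)}\big(K(u)+\Lambda^{-d/4}\big)^\beta .$$

*Proof.* This is essentially (2.2) for the metric $r^{-2}g$. We deduce the uniformity in $r$ from the fixed-metric statement.

Suppose the ratio $D_j$ of the two sides tends to infinity along some sequence. The left side is $O(\Lambda^{d/2})$ by (1.1), so $\Lambda_j\to\infty$. Then (2.2) on $M$ forces $r_j\to0$.

Let $g_j$ be the pullback of $r_j^{-2}g$ by $y\mapsto\exp_{x_j}(r_jy)$. It tends to the Euclidean metric in $C^\infty(B_4)$. Put $v_j(y)=r_j^{d/2}u_j(\exp_{x_j}(r_jy))$. By (2.1),
$$\|(\Delta_{g_j}+\Lambda_j^2)^lv_j\|_{L^2(B_4)}\lesssim_l\Lambda_j^l\qquad(l\ge0).$$
Fix $\zeta\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. By commuting and using interior elliptic estimates, we get the same bounds for $\zeta v_j$. Also, the norm of $v_j$ on any $\Lambda_j^{-1/2}$-tube about a unit $g_j$-geodesic is at most $K(u_j)$.

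In a flat torus choose disjoint balls $B(a_k,4\rho_k)$, with $\rho_k\to0$, which all miss a fixed open set $U$. If $j=j(k)$ grows fast enough, there is a smooth metric $G$ on the torus, flat outside these balls, whose pullback by $y\mapsto a_k+\rho_ky$ equals $\rho_k^2g_j$ on $B_3$. Define
$$\psi_k(a_k+\rho_ky)=\rho_k^n(\zeta v_j)(y),\qquad \Lambda_k'=\Lambda_j/\rho_k .$$
Then $\|\psi_k\|\to0$ and $\|(\Delta_G+\Lambda_k'^2)^l\psi_k\|\lesssim\Lambda_k'^{\,l}$ for $l\le n$.

Cut a unit $G$-geodesic into pieces of length $\rho_k/4$ and cover the corresponding tubes by thinner ones. For $j(k)$ large this gives $K_1(\psi_k)\le C_kK(u_j)$, with $C_k$ depending only on $\rho_k$.

Add to $\psi_k$ a term $c_k\zeta_0(z)e^{i\Lambda_k'z_1}$, where $0\ne\zeta_0\in C_c^\infty(U)$ is fixed and $c_k$ makes the total norm $1$. This term satisfies the same quasimode bounds and has $K_1=O(\Lambda_j^{-d/4})$. Now (2.2) for the single metric $G$ gives $D_{j(k)}=O(C_k')$, with $C_k'$ depending only on $\rho_k$. We could have chosen $j(k)$ with $D_{j(k)}\ge kC_k'$, a contradiction. ∎

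Write $K=K(u)$. For $\alpha>0$ let $\Omega=\{|u|>\alpha\}$, and define $r$ by $\alpha^2=(\lambda/r)^{d/2}$. We claim that
$$\alpha^2|\Omega|\lesssim rK^{\kappa_0},\qquad\kappa_0=2q_0\beta/(n+1). \tag{3.1}$$
We may assume $\Omega\ne\emptyset$. Then (2.4) gives $(\lambda r)^{-d/4}=\alpha\lambda^{-d/2}\lesssim K$.

If $r<\lambda^{-1}$, then $K\gtrsim1$, and (3.1) follows from (1.1) because $\alpha^p=\alpha^2\lambda/r$.

Suppose $r>1$. Since $O(\lambda^{d/2})$ unit tubes cover $M$, we have $K\gtrsim\lambda^{-d/4}$. Lemma 3.1 at scale $1$ and Chebyshev's inequality give $\alpha^2|\Omega|\lesssim r^{d(q_0-2)/4}K^{q_0\beta}$. This implies (3.1), since $d(q_0-2)/4<1$.

Suppose finally that $\lambda^{-1}\le r\le1$. Lemma 3.1 and Chebyshev's inequality give
$$|\Omega\cap B(x,r)|\lesssim r\alpha^{-2}K^{q_0\beta}=r^{(n+1)/2}\lambda^{-d/2}K^{q_0\beta}. \tag{3.2}$$
We now use Bourgain's weak-type argument [Bo], as in [S4]. Given a large $C_0$, choose $\Omega'=\bigcup\Omega_i\subset\Omega$ with $|\Omega'|\ge c(C_0)|\Omega|$, such that each $\Omega_i$ lies in a ball of radius $r$ and distinct $\Omega_i$ are $C_0r$-separated. Put $a_i=1_{\Omega_i}u/|u|$. Then
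$$\alpha|\Omega'|\le\Big|\Big\langle u,\sum a_i\Big\rangle\Big|\le2\Big\|X\sum a_i\Big\|.$$
Square this inequality. Bound the diagonal terms by the dual of (1.1), and the others by (2.3):
$$\alpha^2|\Omega'|^2\le C\lambda^{2/p}\sum_i|\Omega_i|^{1+\frac2{n+1}}+CC_0^{-d/2}\alpha^2|\Omega'|^2 .$$
For $C_0$ large the last term is absorbed. Inserting (3.2) proves (3.1).

Estimate (3.1) says that $\|u\|_{L^{p,\infty}}^p\lesssim\lambda K^{\kappa_0}$. Since $\|u\|_p^p\lesssim\|u\|_{L^{p,\infty}}^{p-2}\|u\|_{L^{p,2}}^2$, the Lorentz bound proves Theorem 1 with $\kappa=\kappa_0(p-2)/p^2$. ∎

## 4. Concentration forces a stable or focusing geodesic

**Proposition 4.1.** Let $u_j$ be narrow. Suppose that $\|u_j\|^2_{L^2(T_{\lambda_j}(\gamma_j))}\ge cr_j$, where $c>0$, $r_j=|\gamma_j|\to r_\infty$ and $\lambda_jr_j\to\infty$. Suppose the initial vectors of $\gamma_j$ converge to that of a geodesic $\gamma$. Then $\gamma$ is closed. It is stable if $r_\infty>0$, and focusing if $r_\infty=0$.

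We need the following uncertainty principle.

**Lemma 4.2.** Let $B_1,B_2$ be bounded self-adjoint operators, and suppose that $\|\phi\|$, $\|\psi\|$, $\|B_1\phi\|$ and $\|B_2\psi\|$ are at most $1$. Suppose that for some real $\Xi\ne0$,
$$\|(i[B_2,B_1]-\Xi)e^{isB_1}\psi\|\le\delta|\Xi|\qquad(0\le s\le1).$$
Then $|\langle\phi,\psi\rangle|\lesssim(\delta+|\Xi|^{-1})^{1/5}$.

*Proof.* Put $\eta=\delta+|\Xi|^{-1}$, which we may assume is at most $1$, and $\psi_s=e^{isB_1}\psi$. Differentiating $e^{-isB_1}B_2e^{isB_1}\psi$ gives $\|(B_2-s\Xi)\psi_s\|\le\eta|\Xi|$. Since $B_2$ is self-adjoint,
$$|\langle\psi_s,\psi_{s'}\rangle|\le\min\big(1,\,2\eta/|s-s'|\big)\le\big(2\eta/|s-s'|\big)^{1/2}.$$
Also $|\langle\phi,\psi_s-\psi\rangle|\le s$. Averaging over $0\le s\le t$ gives $|\langle\phi,\psi\rangle|\le t+C(\eta/t)^{1/4}$. Take $t=\eta^{1/5}$. ∎

*Proof of Proposition 4.1.* We drop the index $j$, pass to subsequences freely, and use the standard semiclassical calculus [Zw]. If $r_\infty>0$, we replace $\gamma_j$ by a subsegment of fixed length $r<\varepsilon/10$ that still carries mass $\gtrsim1$, and rename $r_\infty=r$. This only moves the origin of $\gamma$. Put
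$$h=\lambda^{-1},\qquad w=(rh)^{1/2},\qquad\theta=w/r=h/w .$$
Then $h\le w\le\theta\to0$. Take Fermi coordinates $z=(s,y)$ along $\gamma_j$, converging to Fermi coordinates along $\gamma$. The tube lies in $Z=\{|s|\le2r,\ |y|\le Cw\}$. We call $(s/r,y/w)$ the rescaled variables.

**Step 1: a test function.** Let $F=r^{-1/2}1_Zu$, so that $\|F\|\asymp1$. Since $\|F\|^2=r^{-1/2}\langle F,u\rangle\le2r^{-1/2}\|XF\|$, we have $r^{-1}\langle X^2F,F\rangle\gtrsim1$.

Cut $Z$ into $N$ slabs of equal length in $s$, and write $F=\sum F_i$ accordingly. By the dual of (2.1), the terms $r^{-1}\langle X^2F_k,F_i\rangle$ with $|i-k|\le1$ contribute $O(1/N)$ for large $j$. Fix $N$ large. Then $r^{-1}|\langle X^2F_k,F_i\rangle|\gtrsim1$ for two non-adjacent slabs, on which, say, $s-s'\gtrsim r$.

By the first variation formula, the smooth function $\varrho^2-(s-s')^2$ vanishes to second order on $\{y=y'=0\}$. It therefore equals $w^2\mathcal Q$, where $\mathcal Q$ is bounded in $C^1$ in the rescaled variables. Thus
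$$\lambda\big(\varrho-(s-s')\big)=\frac{r\mathcal Q}{\varrho+s-s'}$$
is also bounded in $C^1$ on our pair of slabs.

Let $G_\pm$ be $(rw^d)^{1/2}e^{\mp i\lambda s}F$, written in the rescaled variables. These functions are bounded in $L^2$. By (2.3),
$$r^{-1}\langle X^2F_k,F_i\rangle=\sum_\pm\langle\mathcal T_\pm G_\pm,G_\pm\rangle+o(1),$$
where the kernels of $\mathcal T_\pm$ are uniformly bounded and uniformly Lipschitz on a fixed product of slabs. By Arzelà–Ascoli, $\mathcal T_\pm$ converge in norm to compact operators. So $G_+$ and $G_-$ cannot both tend weakly to zero.

After replacing $u$ by $\bar u$ if necessary, we obtain a fixed $\varphi\in C_c^\infty$ such that
$$|\langle u,f\rangle|\gtrsim1,\qquad f=\zeta(z)\,r^{-1}w^{-d/2}e^{i\lambda s}\varphi(s/r,y/w). \tag{4.1}$$
Here $\zeta\in C_c^\infty(\{|z|<\varepsilon\})$ is fixed and equals $1$ on $Z$.

**Step 2: localization.** Put $\|v\|_*=r^{1/2}\|(1+r^{-1}\operatorname{dist}(\cdot,\gamma_j(0)))v\|$. The dual of (2.1), summed over dyadic annuli, gives
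$$\|\chi_1(\lambda-P)v\|\lesssim\|v\|_*\qquad(\chi_1\in\mathcal S(\mathbb R)). \tag{4.2}$$
Also $\|f\|_*\lesssim\|(1+|\cdot|)\varphi\|$. By approximation, we may therefore assume in (4.1) that $\hat\varphi\in C_c^\infty$ instead. Then $\mathrm{WF}_h(f)\subset\operatorname{supp}\zeta\times\{ds\}$, and directly from (4.1),
$$\|f\|_*\lesssim1,\qquad\|yf\|_*+\|s\,hD_yf\|_*\lesssim w,\qquad\|hD_yf\|_*\lesssim\theta. \tag{4.3}$$
Compactly microlocalized pseudodifferential operators are uniformly bounded for $\|\cdot\|_*$. Indeed, their commutators with the distance function are $O(h)$, and $h\le r$.

Let $\Phi_t$ be the Hamilton flow of $|\xi|_g$, and let $\eta$ be dual to $y$. Take a flow box containing $\Phi_t(\mathrm{WF}_h(f))$ for $|t|\le2\varepsilon$. On it, let $y^0,\eta^0$ be the values of $y,\eta$ at the point where the orbit crosses $\{s=0\}$. These functions are flow invariant, and they are symplectic coordinates on the local space of orbits in $S^*M$.

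They equal $y,\eta$ when $s=0$, and they vanish when $y=\eta=0$. By Taylor's formula, $y^0$ is a smooth linear combination of the components of $y$ and $s\eta$, while $\eta^0$ is a smooth linear combination of those of $y$ and $\eta$.

Write $(q_1,\dots,q_{2d})=(y^0,\eta^0)$. Quantize $q_a$ to a compactly microlocalized self-adjoint operator $Q_a$ that commutes with $P$ modulo $O(h^\infty)$ in the flow box. This is done by solving transport equations for the lower order terms.

Put $\phi=Xf$. Since $X$ involves only times $|t|<\varepsilon$, we have $Q_a\phi=XQ_af+O(h^\infty)$. After multiplying $f$ by a small constant, (4.2) and (4.3) give
$$\|\phi\|\le1,\qquad\|Q_a\phi\|\le\omega_a,\qquad\text{where }\ \omega_a=\begin{cases}w,&a\le d,\\ \theta,&a>d.\end{cases} \tag{4.4}$$
By (4.2), also $\|(hP-1)\phi\|=O(h)$. Hence every defect measure of $\phi$ is supported on a fixed short segment $\Sigma$ of the lift of $\gamma$ to $S^*M$. Finally, $\|Xu-u\|\to0$, so (4.1) and (4.2) give $|\langle u,\phi\rangle|\ge c_0>0$.

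**Step 3: recurrence.** Put $V(t)=e^{it(\lambda-P)}$ and $m(t)=\limsup_j|\langle V(t)\phi,\phi\rangle|$. Since $u_j$ is narrow, $\langle u,V(t)\phi\rangle=\langle u,\phi\rangle+o(1)$ for each fixed $t$. So for all $L>0$ and $N\ge1$,
$$c_0^2\le\limsup_j\Big\|\frac1N\sum_{k=1}^NV(kL)\phi\Big\|^2\le\frac1{N^2}\sum_{k,l=1}^Nm((k-l)L).$$
Hence $m(kL)\ge c_1>0$ for all $k$ in an infinite set $\mathcal K\subset\mathbb N$.

If $\gamma$ were not closed, $\Sigma$ and $\Phi_t\Sigma$ would be disjoint for large $t$. Egorov's theorem would then give $m(t)=0$. So $\gamma$ is closed. Let $L$ be a period, and let $S:(J(0),J'(0))\mapsto(J(L),J'(L))$ be the linear Poincaré map on normal Jacobi fields.

**Step 4: the Poincaré map.** Fix $k\in\mathcal K$ and indices $a,b$. Put $V=V(kL)$ and
$$\psi=V\phi,\qquad B_1=Q_a/\omega_a,\qquad B_2=VQ_bV^{-1}/\omega_b .$$
By Egorov's theorem, $D=\frac ih[VQ_bV^{-1},Q_a]$ is pseudodifferential with principal symbol $\{q_b\circ\Phi_{-kL},q_a\}$. This bracket is flow invariant near $\Sigma$. So its limit as $j\to\infty$ is a constant $\beta_{ab}(k)$ on $\Sigma$.

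The defect measures of $\psi$ are supported on $\Sigma$, so $\|(D-\beta_{ab}(k))\psi\|\to0$. Moreover, for $0\le s\le1$,
$$\|[D,e^{isB_1}]\|\le\|[D,B_1]\|=O_k(h/\omega_a)\to0 .$$
If $\beta_{ab}(k)\neq0$, Lemma 4.2 therefore applies with $\Xi=\beta_{ab}(k)h/(\omega_a\omega_b)$ and $\delta\to0$. Since $m(kL)\ge c_1$, we get
$$|\beta_{ab}(k)|\le C\lim_j\omega_a\omega_b/h,$$
with $C$ independent of $k\in\mathcal K$.

The bracket with $y^0_a$ differentiates in $\eta_a^0$, and conversely, up to sign. So the $\beta_{ab}(k)$ are, up to sign and order, the entries of $S^{-k}$. Since $w^2/h=r$, $w\theta/h=1$ and $\theta^2/h=1/r$, we obtain
$$S^{-k}=\begin{pmatrix}O(1)&O(r_\infty)\\O(1/r_\infty)&O(1)\end{pmatrix}\qquad\text{uniformly for }k\in\mathcal K .$$
When $r_\infty=0$, this means that the upper right block is zero and the lower left block is unrestricted.

By the Jordan form, if the $k$-th and $(-k)$-th powers of a matrix are bounded along an infinite set of $k$, then all its integer powers are bounded.

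If $r_\infty>0$, this applies to the symplectic matrix $S$, so $\gamma$ is stable.

If $r_\infty=0$, consider the integers $k$ for which $S^k$ preserves $\{J(0)=0\}$. They form a subgroup $k_0\mathbb Z$ containing $\mathcal K$. Let $A$ be the restriction of $S^{k_0}$ to this subspace. For $k\in\mathcal K$, the diagonal blocks of $S^{-k}$ are $A^{-k/k_0}$ and its inverse transpose. So all integer powers of $A$ are bounded, and $\gamma$ is focusing with period $k_0L$. ∎

## 5. Gaussian beams and the proof of Theorem 2

**Proposition 5.1.** If $M$ has a stable closed geodesic, there is a narrow sequence with $K_1(u_j)\gtrsim1$. If $M$ has a focusing closed geodesic, there is a narrow sequence that satisfies (S) and has $K(u_j)\gtrsim1$.

*Proof.* We recall the leading order Gaussian beam [R] along a geodesic of period $L$. Let $\Gamma_0$ be complex symmetric with $\operatorname{Im}\Gamma_0>0$. Let $J(s)$ be the matrix Jacobi field with $J(0)=I$ and $J'(0)=\Gamma_0$. Then $J$ is invertible, $\Gamma=J'J^{-1}$ is symmetric, and $\operatorname{Im}\Gamma=(J^{-1})^*(\operatorname{Im}\Gamma_0)J^{-1}$. On the normal bundle, the function
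$$G(s,Y)=\pi^{-d/4}(\det\operatorname{Im}\Gamma_0)^{1/4}(\det J(s))^{-1/2}e^{i\Gamma(s)Y\cdot Y/2}$$
has norm $1$ on each fibre. It solves
$$2i\partial_sG+\Delta_YG-\langle R(Y,\dot\gamma)\dot\gamma,Y\rangle G=0,$$
a unitary evolution with $L$-periodic coefficients. In Fermi coordinates, $\Delta+\lambda^2$ applied to $\lambda^{d/4}e^{i\lambda s}G(s,\lambda^{1/2}y)$ is $O_{\Gamma_0}(\lambda^{1/2})$ in $L^2$, locally in $s$.

*Choice of $\Gamma_0$.* In the stable case, $S$ generates a relatively compact group. It therefore fixes a point $\Gamma_0$ of the Siegel upper half space, and $G(L)=e^{i\alpha}G(0)$ for some real $\alpha$. Put $\delta=0$ and fix a small $r>0$.

In the focusing case,
$$S=\begin{pmatrix}A^{-T}&0\\B&A\end{pmatrix},\qquad AQA^T=Q\ \text{ for some real }Q>0, \tag{5.1}$$
because the integer powers of $A$ are bounded. For small $r$, take $\Gamma_0=iQ/r$. Then $\Gamma(L)=BA^T+\Gamma_0$. Since $G(0)$ is a Gaussian of width $r^{1/2}$, we have $\|G(L)-e^{i\alpha}G(0)\|\le\delta:=Cr$ for some real $\alpha$.

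In both cases, unitarity gives $\|G(s+L)-e^{i\alpha}G(s)\|\le\delta$ for all $s$. For $0\le s\le r$ we have $\|J(s)\|\lesssim1$ and $\operatorname{Im}\Gamma(s)\gtrsim1/r$. So $G(s)$ has mass $\gtrsim1$ in $\{|Y|\le r^{1/2}\}$. In the focusing case these constants do not depend on $r$.

*Closing the beam.* Take $\lambda$ large with $\lambda L+\alpha\in2\pi\mathbb Z$. Choose $0\le\zeta\in C_c^\infty(\mathbb R)$ with $\sum_k\zeta(s+kL)=1$ and $\zeta=1$ near $0$. On the normal bundle over $\mathbb R/L\mathbb Z$, consider
$$\lambda^{d/4}\sum_k\zeta(s+kL)e^{i\lambda(s+kL)}G(s+kL,\lambda^{1/2}y).$$
Cut it off to a fixed small neighbourhood of the zero section. Push it forward to a function $v$ on $M$ by summing over preimages. Since $\sum_k\zeta'(s+kL)=0$,
$$\|v\|\lesssim1,\qquad\|(P-\lambda)v\|\le\lambda^{-1}\|(\Delta+\lambda^2)v\|\le C\delta+O_r(\lambda^{-1/2}).$$

We claim that $K_r(v)\gtrsim1$ for arbitrarily large such $\lambda$. Branches of $\gamma$ crossing $\gamma([0,r])$ transversally contribute $o(1)$ in the tube. If $L=k_0L_0$, where $L_0$ is the least period, then $k_0$ sheets overlap, with relative phases $e^{i\lambda lL_0}$ for $0\le l<k_0$. As $\lambda$ varies, $e^{i\lambda L_0}$ cycles through the $k_0$-th roots of $e^{-i\alpha}$. Averaging over these roots removes the cross terms. So for one root the mass in the tube is at least that of the sheet $l=0$, up to $o(1)$. This proves the claim.

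In the stable case keep $r$ fixed and let $\lambda_j\to\infty$. In the focusing case let $r_j\to0$, and choose $\lambda_j$ very large in terms of $r_j$. In both cases $\|(P-\lambda_j)v_j\|\to0$. Let $v_j'$ be the projection of $v_j$ to a sufficiently slowly shrinking window about $\lambda_j$. Then $\|v_j-v_j'\|\to0$, and (2.1) gives $K(v_j-v_j')\to0$. It follows that $K_{r_j}(v_j')\gtrsim1$ and $\|v_j'\|\asymp1$. Take $u_j=v_j'/\|v_j'\|$. This settles the stable case.

It remains to check (S) for $v_j$ in the focusing case. First, $K_{1/\lambda}(v)\le C_r\lambda^{-d/4}$, which tends to zero by the choice of $\lambda_j$.

Next, write $J=J_1+ir^{-1}J_2Q$, where $J_1,J_2$ are real and independent of $r$, with $J_2(0)=0$ and $J_2'(0)=I$. Conjugate points are isolated, so $\det J_2$ has finitely many zeros in $\operatorname{supp}\zeta$. The part of $v$ coming from $\epsilon$-neighbourhoods of these zeros has norm $O(\epsilon^{1/2})$. Elsewhere $|\det J|\gtrsim_\epsilon r^{-d}$ for small $r$, so $|G|^2\lesssim_\epsilon r^{d/2}$. Unit tubes have volume $O(\lambda^{-d/2})$. Hence $K_1(v)\lesssim\epsilon^{1/2}+C_\epsilon r^{d/4}$, and $K_1(v_j)\to0$. ∎

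*Proof of Theorem 2.* (a) Suppose a narrow sequence satisfies (S) but $\|u_j\|_p\ne o(\lambda_j^{1/p})$. By Theorem 1, $K_{r_j}(u_j)\gtrsim1$ along a subsequence. By (S) and the comparability of nearby scales, $r_j\to0$ and $\lambda_jr_j\to\infty$. Proposition 4.1 then gives a focusing closed geodesic. The converse follows from Proposition 5.1 and Theorem 1.

(b) This follows directly from Propositions 4.1 and 5.1.

(c) Sufficiency follows from (2.4), (b) and (a). Necessity follows from Theorem 1, (2.4) and Proposition 5.1. ∎

## 6. Proof of Theorem 3

We construct a warped product in which, along a sparse sequence of frequencies $\lambda$, about $\lambda^{1/3}$ consecutive angular momenta share the same eigenvalue. This is enough to focus at a caustic on a tube of length $\lambda^{-1/3}$, but too few to concentrate on a unit tube. The use of transversality to preserve multiplicities follows an idea of Arnold and Colin de Verdière [C1].

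### 6.1. Separation of variables

Let $g=f(x)(dx^2+g_{S^{n-1}})$, where $f>0$ is a smooth function on a circle. Put $b=(n-2)/4$. If $Y$ is a spherical harmonic of degree $m$, then $f^{-b}v(x)Y$ is an eigenfunction of frequency $\lambda$ exactly when
$$v''+(\lambda^2f-W_f)v=(m+2b)^2v,\qquad W_f=f^{-b}(f^b)''-4b^2. \tag{6.1}$$
Call $(\lambda,m)$, with $\lambda>0$ and $m\in\{0,1,2,\dots\}$, a *pair* of $f$ if (6.1) has a nonzero periodic solution. Call it *simple* if that solution is unique up to scalars.

For a variation $\dot f=f\xi$, integration by parts gives
$$\int(\lambda^2\dot f-\dot W_f)F=\int\xi\,\mathcal D_\lambda F,\qquad \mathcal D_\lambda F=\lambda^2fF-bF''+2b^2(Ff'/f)'. \tag{6.2}$$
So, at fixed $m$, the first variations of $\lambda^2$ are the eigenvalues of the matrix $-\int\xi\,\mathcal D_\lambda(v_iv_k)$. Here $v_i$ is a real basis of periodic solutions, orthonormal in $L^2(f\,dx)$.

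**Lemma 6.1.** Suppose $f$ is affine and nonconstant on an open interval $R$. Let $\mathcal P$ be a finite set of simple pairs of $f$.

(a) There are finitely many $\beta_i\in C_c^\infty(R)$, and smooth functionals $\tau_i$ on a $C^2$-neighbourhood of $f$ with $\tau_i(f)=0$, such that all elements of $\mathcal P$ are simple pairs of $\mathcal R\tilde f:=\tilde f+\sum\tau_i(\tilde f)\beta_i$.

(b) Given $\Lambda$, there are arbitrarily $C^\infty$-small perturbations of $f$, supported in $R$, with the following properties. They retain the pairs in $\mathcal P$. All pairs with $\lambda\le\Lambda$ are simple, and two of them have the same $\lambda$ only if both lie in $\mathcal P$.

*Proof.* Let $(\lambda_i,m_i)$ be finitely many distinct pairs, and let $v_i,\tilde v_i$ be nonzero real solutions of the corresponding equations. We claim that the functions $\mathcal D_{\lambda_i}(v_i\tilde v_i)$ are linearly independent on every subinterval of $R$.

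After a translation and possibly a reflection, $f=ax$ on $R$ with $a>0$. Continue the equation and its solutions analytically to $x>0$. The Liouville–Green asymptotics for the solutions and their derivatives [O, Ch. 6] give, as $x\to\infty$,
$$x^{-1/2}\mathcal D_{\lambda_i}(v_i\tilde v_i)=c_i+c_i'\cos(2\phi_i+c_i'')+o(1),\qquad \phi_i=\tfrac23\sqrt a\,\lambda_ix^{3/2}-\frac{m_i(m_i+n-2)}{\sqrt a\,\lambda_i}x^{1/2}.$$
Here $c_i'$ is a nonzero multiple of $1+4b$. The functions $e^{2i\phi_l}$ and $e^{2i(\phi_l+\phi_k)}$ have mean zero on $[1,\infty)$, and so does $e^{2i(\phi_l-\phi_k)}$ for $l\ne k$. The claim follows.

Taking $\tilde v_i=v_i$, we see that the frequencies of any finite set of simple pairs depend submersively on perturbations supported in any given subinterval of $R$. The implicit function theorem gives (a).

For (b), first work in one half of $R$. There are finitely many pairs with $\lambda\le\Lambda+2$. By the claim, there is a $\xi$ whose first variation vanishes on $\mathcal P$ and whose variation matrix has a nonzero off-diagonal entry at each double pair. The curve $t\mapsto\mathcal R(f+tf\xi)$ has tangent $f\xi$ at $t=0$. So for small $t\ne0$, all its pairs with $\lambda\le\Lambda+1$ are simple. Now use submersivity in the other half of $R$ to separate the frequencies while keeping $\mathcal P$ fixed. ∎

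### 6.2. Admissible profiles

Put $I=[0.5,0.6]$, $\mathcal E=[0.6,0.7]$ and
$$A_f(\nu)=\int(f-\nu^2)_+^{1/2}\,dx .$$
Call $f$ *admissible* if it satisfies the following conditions.

- **(A1)** It has exactly two critical points: a minimum with value below $0.1$, and a maximum at $x=0$ with $f(0)=1$ and $f''(0)=0$. We write $\{f>E\}=(x_-(E),x_+(E))$.
- **(A2)** We have $|x_+'|>|x_-'|$ on $\mathcal E$, and the interval $x_+(\mathcal E)$ has length greater than $10$.
- **(A3)** It is affine and nonconstant on an open interval $R\subset\{f<0.1\}$.
- **(A4)** We have $A_f'=-\pi N_0$ on an open interval $I_f\subset I$, for some positive integer $N_0$.

**Lemma 6.2.** Admissible profiles exist.

*Proof.* If $\rho(E)=-\frac d{dE}|\{f>E\}|$, then $-A_f'(\nu)=\nu\,\mathcal A\rho(\nu^2)$, where
$$\mathcal A\rho(e)=\int_e^1\rho(E)(E-e)^{-1/2}\,dE .$$
The round sphere profile $F=\operatorname{sech}^2x$ has $A_F=\pi(1-\nu)$. Modify it on $\{F>1-\epsilon\}$ to a smooth even $\tilde F$ whose only critical point is a degenerate maximum of value $1$. Let $\rho_F,\tilde\rho$ be the two densities. Their difference is supported in $[1-\epsilon,1]$ and tends to $0$ in $L^1$ as $\epsilon\to0$.

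Choose $\zeta\in C_c^\infty(0.2,0.5)$ equal to $1$ on $[0.25,0.36]$. Then $\psi=\zeta\,\mathcal A(\rho_F-\tilde\rho)$ is smooth and small in $C^1$. By Abel's inversion formula,
$$\rho_1(E)=-\frac1\pi\int_E^\infty\psi'(s)(s-E)^{-1/2}\,ds$$
satisfies $\mathcal A\rho_1=\psi$. It is smooth, uniformly small, and zero for $E\ge0.5$. So $\rho=\tilde\rho+\rho_1$ is positive on $[0.1,1)$, and $\nu\,\mathcal A\rho(\nu^2)=\pi$ on $I$.

Take a smooth $\theta(E)\in(0,1)$ equal to $\frac12$ near $1$ and to $\frac23$ on $\mathcal E$. Define $f$ above the level $0.15$ by
$$x_\pm(1)=0,\qquad x_+'=-N_0\theta\rho,\qquad x_-'=N_0(1-\theta)\rho .$$
Near its maximum, $f=\tilde F(x/N_0)$ is smooth. Condition (A4) holds, and (A2) holds for large $N_0$. Complete $f$ below the level $0.15$ to a positive periodic function satisfying (A1) and (A3). ∎

Let $h=\lambda^{-1}$ and $H_f=h^2\partial_x^2+f-h^2W_f$. Then $(\lambda,m)$ is a pair exactly when $\nu_m^2$ is an eigenvalue of $H_f$, where $\nu_m=h(m+2b)$.

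Under (A1), energies $\nu^2$ with $\nu\in I$ correspond to a single well with two simple turning points. We use the following classical facts [O, Chs. 6, 11, 13; HR; C2]. They hold as $h\to0$, uniformly for $\nu\in I$ and for $f$ in compact smooth finite-parameter families. Here $v$ is a real normalized eigenfunction with eigenvalue $\nu^2$.

**(W1)** These eigenvalues are simple and are separated by $\gtrsim h$. For each $D$, they agree up to $O(h^D)$ with those given by the Bohr–Sommerfeld rule
$$\mathcal S_D(\nu,h;f):=A_f(\nu)+\sum_{1\le l<D}h^lS_l(\nu;f)\in\pi h\mathbb Z .$$
The $S_l$ are smooth in $\nu$ and in the parameters, and depend only on $f$ near $\{f\ge\nu^2\}$.

**(W2)** We have $v=O(h^\infty)$ on $\{f\le0.2\}$. On $\{f\ge0.4\}$,
$$v=\operatorname{Re}\big(c\,(f-\nu^2)^{-1/4}e^{i\Theta_\nu/h}\big)+O(h),\qquad\Theta_\nu(x)=\int_0^x(f-\nu^2)^{1/2},\qquad|c|\asymp1 .$$
The error remains $O(h)$ after applying powers of $h\partial_x$.

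**(W3)** We have $\|v\|_\infty\lesssim h^{-1/6}$. With $a=|f'(x_+(\nu^2))|$, locally uniformly in $t$,
$$h^{1/6}v\big(x_+(\nu^2)+h^{2/3}t\big)=c'\operatorname{Ai}(a^{1/3}t)+o(1),\qquad|c'|\asymp1 .$$

### 6.3. Creating a large multiplicity

**Lemma 6.3.** Let $f$ be admissible, let $\mathcal P$ be a finite set of simple pairs, and let $k\ge2$. For every sufficiently large $\lambda$ there are an admissible $\tilde f$ and a set $\mathcal M$ of $N=\lfloor\lambda^{1/3}\rfloor$ consecutive integers such that:

- $\|\tilde f-f\|_{C^k}=O(\lambda^{-1})$, and $\tilde f-f$ is supported in $R\cup\{0.25\le f\le0.8\}$;
- $\nu_m\in I$ for all $m\in\mathcal M$;
- all elements of $\mathcal P\cup(\{\lambda\}\times\mathcal M)$ are simple pairs of $\tilde f$.

*Proof.* Construct the map $\mathcal R$ of Lemma 6.1 using only half of $R$, so that (A3) survives. Let $D$ be a large integer depending on $k$.

**Step 1: approximate coincidence.** Choose $\nu_*<\nu^*$ in $I_f$. The first variation of $A_f(\nu)$ is $\frac12\int\dot f\,(f-\nu^2)_+^{-1/2}$. The functions $(f-\nu_*^2)^{-1/2-l}$, $l\ge0$, are linearly independent on $U=\{\nu_*<\sqrt f<\nu^*\}$. So there are $\alpha_0,\dots,\alpha_{2D}\in C_c^\infty(U)$ such that, for $f_z=f+\sum z_l\alpha_l$, the map from $z$ to the $2D$-jet of $A_{f_z}$ at $\nu_*$ is a local diffeomorphism at $z=0$.

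Choose an integer $k_h$ such that
$$\ell_h(\nu)=\pi hk_h-\pi N_0(\nu-2bh)$$
differs from $A_f$ by $O(h)$ on $I_f$. By the implicit function theorem, there is $z=z(h)=O(h)$ such that $\mathcal S_D(\cdot,h;f_z)$ and $\ell_h$ have the same $2D$-jet at $\nu_*$.

Let $\mathcal M$ consist of the first $N$ integers above $m_*=\lambda\nu_*-2b$. For $m\in\mathcal M$ we have $\nu_m-\nu_*=O(h^{2/3})$ and $\ell_h(\nu_m)\in\pi h\mathbb Z$. The correction $\mathcal R$ does not change $\mathcal S_D$. So by (W1), $H_{\mathcal Rf_z}$ has eigenvalues
$$E_m=\nu_m^2+O(h^D)\qquad(m\in\mathcal M). \tag{6.3}$$
Let $v_m$ be the real normalized eigenfunctions, and $c_m$ their constants in (W2).

**Step 2: perturbations that preserve the action.** For small $\sigma\in C_c^\infty(0.5,0.8)$, define $f^\sigma$ by
$$f^\sigma\big(x+\sigma(f_z(x))\big)=f_z(x).$$
This translates each superlevel set, so $A_{f^\sigma}=A_{f_z}$. Note that $\mathcal Rf_z=f$ on $\{f\ge0.4\}$. The linearization in $\sigma$ is $\dot f=-\sigma(f)f'$. By (6.2), it changes $E_m$ by $\int\sigma\Psi_m\,dE$, where
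$$\Psi_m(E)=\frac{h^2}{E}\Big[\mathcal D_\lambda(v_m^2)\Big]_{x_-(E)}^{x_+(E)} .$$
We claim that
$$\Big\|\sum t_m\Psi_m\Big\|_{L^2(\mathcal E)}\gtrsim|t|\qquad(t\in\mathbb R^{\mathcal M}). \tag{6.4}$$

Assume $|t|=1$. Put $\Theta=\Theta_{\nu_*}$ and $\vartheta(x)=\int_0^x\nu_*(f-\nu_*^2)^{-1/2}$. On $\{f\ge0.4\}$, Taylor's formula gives
$$\Theta_{\sqrt{E_m}}/h=\Theta/h-(m-m_*)\vartheta+O(h^{1/3}).$$
Hence (W2) gives
$$\sum t_mh^2\mathcal D_\lambda(v_m^2)=T_0a_0+a_1\operatorname{Re}\big(e^{2i\Theta/h}T(\vartheta)\big)+O(h^{1/3}N^{1/2}),$$
where
$$a_0=\frac f{2\sqrt{f-\nu_*^2}},\qquad a_1=\frac{f+4b(f-\nu_*^2)}{2\sqrt{f-\nu_*^2}}>0,$$
$$T_0=\sum t_m|c_m|^2,\qquad T(\vartheta)=\sum t_mc_m^2e^{-2i(m-m_*)\vartheta}.$$
The error is $O(h^{1/6})$. Also $|T_0|+|T|\lesssim N^{1/2}$ and $|T'|\lesssim N^{3/2}$.

Up to this error, $\sum t_m\Psi_m$ is a sum of five terms with phases $0$, $\pm2\Theta(x_+(E))/h$ and $\pm2\Theta(x_-(E))/h$. The derivative of $\Theta(x_\pm(E))$ is $(E-\nu_*^2)^{1/2}x_\pm'(E)$. So by (A2), any two of the five phases have derivatives differing by $\gtrsim h^{-1}$ on $\mathcal E$. One integration by parts bounds all cross terms by $O(hN^2)=O(h^{1/3})$.

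On $x_+(\mathcal E)$ we have $\vartheta'\ge\frac12$, so by (A2) $\vartheta$ covers an interval of length greater than $\pi$. By Parseval's identity, each oscillating $x_+$ term has squared norm $\gtrsim\sum t_m^2|c_m|^4\gtrsim1$. This proves (6.4).

**Step 3: exact coincidence.** Fix $0\le\zeta\in C_c^\infty(0.5,0.8)$ equal to $1$ on $\mathcal E$. Put
$$\sigma_t=\zeta\sum t_m\Psi_m,\qquad \tilde f_t=\mathcal R(f^{\sigma_t}),\qquad |t|\le h^{D-1}.$$
By (6.4), the Gram matrix $\mathcal G=(\int\zeta\Psi_m\Psi_{m'})$ has uniformly bounded inverse. By (W2), $\|\sigma_t\|_{C^l}\lesssim_l h^{-l-1}|t|$. So $\|\tilde f_t-f\|_{C^k}=O(h)$ if $D$ is large.

The operator $H_{\tilde f_t}-H_{\tilde f_0}$ is multiplication by a function of size $O(h^{-C}|t|)$. Here and below, the exponent $C$ is independent of $D$. This function is the sum of the linearization from Step 2, an error $O(h^{-C}|t|^2)$, and a term supported in $R$, where $v_m=O(h^\infty)$.

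By the spectral gap in (W1) and second order perturbation theory, the perturbed eigenvalues are simple, are continuous in $t$, and satisfy
$$E_m(t)=E_m+(\mathcal Gt)_m+O(h^{-C}|t|^2)+O(h^\infty).$$
Consider the continuous map $t\mapsto t-\mathcal G^{-1}(E_m(t)-\nu_m^2)_{m\in\mathcal M}$. By (6.3), its values have norm $O(N^{1/2}(h^D+h^{2D-2-C}))$. For $D$ large and $h$ small, it maps the ball $|t|\le h^{D-1}$ into itself. Brouwer's theorem gives a $t$ with $E_m(t)=\nu_m^2$ for all $m\in\mathcal M$.

Take $\tilde f=\tilde f_t$. Conditions (A1) and (A2) persist because the perturbation is small and supported away from the critical points. Condition (A3) holds on the unused half of $R$. Condition (A4) holds on $I_f\cap(\nu^*,\infty)$. ∎

### 6.4. The metric

Start with an admissible $f_0$ and $\mathcal P_0=\emptyset$. At stage $j$, apply Lemma 6.3 with $k=j+2$ and a very large $\lambda_j$. Put $\mathcal P_j=\mathcal P_{j-1}\cup(\{\lambda_j\}\times\mathcal M_j)$. Then apply Lemma 6.1(b) on half of the remaining affine interval, with $\Lambda=\lambda_j+1$.

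This gives an admissible $f_j$, as close to $f_{j-1}$ in $C^{j+2}$ as we wish, with the following property:

$(*_j)$ two distinct pairs with the same frequency $\lambda\le\lambda_j$ both belong to $\mathcal P_j$.

By continuity of eigenvalues, $(*_j)$ persists under all sufficiently $C^2$-small perturbations that retain the pairs in $\mathcal P_j$. Being a pair is preserved under $C^2$ limits. All our perturbations are supported in a fixed compact set on which $f_0'\ne0$.

So, if the steps are small enough, $f_j$ converges in $C^\infty$ to a positive $f$ that satisfies (A1), has all the pairs in every $\mathcal P_j$, and satisfies every $(*_j)$. Fix this $f$.

### 6.5. Improvement for $q\ne p$

By $(*_j)$, every normalized eigenfunction of large frequency $\lambda$ is an orthogonal sum
$$e=f^{-b}\sum_{i=1}^Nv_i(x)Y_i(\omega),\qquad\int fv_i^2=1,\qquad\sum\|Y_i\|^2=1 .$$
The $v_i$ are real, and the harmonics $Y_i$ have degrees at most $\lambda$. We have $N\le2$ unless $\lambda=\lambda_j$ for some $j$, in which case $N\lesssim\lambda^{1/3}$. It suffices to verify (S).

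**The sup norm.** We have $|e|^2\lesssim\lambda^{n-2}\sum v_i^2$, so we need $\sum v_i^2=o(\lambda)$ uniformly. If $\lambda=\lambda_j$, the sum is $O(\lambda^{2/3})$ by (W3).

Otherwise $N\le2$. Suppose $v_i(x_\lambda)^2\gtrsim\lambda$ along a sequence. By (6.1), a subsequence of $\lambda^{-1/2}v_i(x_\lambda+t/\lambda)$ converges locally uniformly to a nonzero $L^2(\mathbb R)$ solution of a constant coefficient equation $V''+cV=0$. There is no such solution. Thus $\|e\|_\infty=o(\lambda^{d/2})$.

**Unit tubes.** Suppose a sequence of eigenfunctions has mass $\gtrsim1$ on $\lambda^{-1/2}$-tubes about unit segments, which converge to a segment of a geodesic $\gamma$. By Proposition 4.1, $\gamma$ is closed and stable.

Along any unit speed geodesic, $\ddot x=f'/(2f^2)$ wherever $\dot x=0$. So either $x$ is constant on $\gamma$ and equals a critical point of $f$, or the zeros of $\dot x$ are isolated. In the first case, the Jacobi equation in the $x$-direction is $J''=\frac{f''}{2f^2}J$. By (A1), $f''\ge0$ at both critical points, so this equation has an unbounded solution. That contradicts stability.

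Thus $\dot x$ has finitely many zeros on the limiting segment. By (2.1), the $\epsilon$-balls about the corresponding points carry mass $O(\epsilon)$. The rest of the tube meets each slice $\{x\}\times S^{n-1}$ inside boundedly many balls of radius $C_\epsilon\lambda^{-1/2}$. On such a ball,
$$\int|Y_i|^2\lesssim_\epsilon\lambda^{-1/2}\|Y_i\|^2 ,$$
by (2.1) on the sphere, or trivially if $n=2$. By Cauchy–Schwarz, the rest of the tube carries mass $O_\epsilon(N\lambda^{-1/2})=O_\epsilon(\lambda^{-1/6})$. Letting $\lambda\to\infty$ and then $\epsilon\to0$ gives a contradiction.

So (S) holds for every sequence of normalized eigenfunctions with $\lambda\to\infty$. By [S4, Theorems 1.1 and 1.2], $\|E_\lambda\|_{2\to q}=o(\lambda^{\mu(q)})$ for all $q\in(2,\infty]\setminus\{p\}$.

### 6.6. Saturation at $q=p$

Let $h=\lambda_j^{-1}$ and $m\in\mathcal M_j$, so that $m\asymp h^{-1}$. The turning points $x_+(\nu_m^2)$ lie within $O(h^{2/3})$ of each other. Let $x_*$ be the largest. Since $\operatorname{Ai}>0$ on $[0,\infty)$, (W3) lets us choose the signs of the $v_m$ so that
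$$v_m\gtrsim h^{-1/6}\quad\text{on }[x_*,x_*+h^{2/3}].$$

Let $\mathbf e_1,\mathbf e_2$ be the first two coordinate vectors of $\mathbb R^n$. Let $Y_m(\omega)$ be the average of the harmonics $(\omega\cdot(\mathbf e_1+i\mathbf a))^m$ over unit vectors $\mathbf a\perp\mathbf e_1$ with $|\mathbf a-\mathbf e_2|\le h^{1/3}$. For $n=2$ this just means $\mathbf a=\mathbf e_2$. The inner product of two such harmonics is $C_m(1-|\mathbf a-\mathbf a'|^2/4)^m$, where $C_m\asymp m^{-(n-2)/2}$. Hence
$$\|Y_m\|^2\lesssim h^{(n-2)/2}\,(h^{1/2}/h^{1/3})^{n-2}=h^{2(n-2)/3}.$$

Fix a small $c>0$. On the set where $\omega_1>0$, $|\omega_2|\le ch^{1/3}$ and $|(\omega_3,\dots,\omega_n)|\le ch^{2/3}$, we have
$$\omega\cdot(\mathbf e_1+i\mathbf a)=e^{i\phi}(1+O(ch)),\qquad\phi=\arg(\omega_1+i\omega_2)=O(ch^{1/3}).$$
So $Y_m=e^{im_0\phi}(1+O(c))$ there for all $m\in\mathcal M_j$, where $m_0=\min\mathcal M_j$.

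The function $e=f^{-b}\sum_{m\in\mathcal M_j}v_mY_m$ is an exact eigenfunction of frequency $\lambda_j$. It has $\|e\|\lesssim h^{-1/6+(n-2)/3}$, and $|e|\gtrsim h^{-1/2}$ on a set of volume $\gtrsim h^{(2n-1)/3}$. Therefore
$$\frac{\|e\|_p}{\|e\|}\gtrsim h^{-\frac{n-1}3+\frac{2n-1}{3p}}=h^{-1/p}=\lambda_j^{1/p}.$$
This proves Theorem 3. ∎
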